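\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Assumption}{Assumption}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}

\newcommand{\convP}{\stackrel{P}{\to}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\var}{Var}

\title{Bootstrapping regression problems with many parameters:\\ the exact dimension threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of the sampling distributions of all least squares contrasts in a linear model with $n$ observations, $p$ parameters, i.i.d.\ errors and an arbitrary fixed design. Resampling the residuals is known to work when $p/n\to0$ and to fail in general otherwise. It has been open how far any other method can go without assumptions on the design. We propose to resample from the error law whose implied residuals best match the observed ones. This procedure is consistent for every design as soon as $n-2p\to\infty$, and no method has this property unless $n-2p\to\infty$. The errors need only have a finite variance and a law which is determined by its characteristic function up to the first zero. If the last requirement is dropped, then $p/n\to0$ is necessary. For designs with small off-diagonal hat matrix entries, including the usual random designs, the same procedure is consistent for all errors with finite variance whenever $\limsup p/n<1$. Prediction intervals, M-estimators and functional responses are treated as applications.
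\end{abstract}

\section{Introduction}

Consider a response vector $Y=(Y_1,\dots,Y_n)'$ generated by the linear model
\begin{equation}\label{mod}
Y=X\beta+\eps .
\end{equation}
Here $X=X_n$ is a deterministic $n\times p$ matrix of rank $p=p_n$, $1\le p<n$, and $\beta\in\R^p$ is unknown. The errors $\eps_i$ are i.i.d.\ with an unknown law $F$, which does not depend on $n$ and has mean zero and finite variance $\sigma^2$. We write $\hat\beta$ for the least squares estimator, $H=X(X'X)^{-1}X'$ for the hat matrix, $M=\mathrm{Id}-H$, and $\hat\eps=MY=M\eps$ for the residuals.

Our aim is to determine how large $p$ may be if $F$, and with it the sampling distributions arising from \eqref{mod}, are to be estimated consistently \emph{whatever the design}. Several standard tasks depend on this.
\begin{enumerate}[(a)]
\item A contrast $v'\hat\beta$ need not be asymptotically normal. The estimated effect of one unit in a short panel, for instance, rests on few observations, and a confidence interval for it depends on the shape of $F$.
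\item Prediction intervals for a new response depend on the shape of $F$ in every design.
\item When $p/n$ does not vanish, even the asymptotic variance of an M-estimator is a complicated functional of $F$.
\end{enumerate}
The following classical design shows that there is a limit to what can be done.

\begin{Example}[Paired observations]\label{E:pairs}
Let $n=2p$, and let the observations come in pairs, each pair having its own unknown mean (Neyman and Scott, 1948). The residuals of a pair are $\pm(\eps_1-\eps_2)/2$. They have the same law whether the errors are $\eps_i$ or $-\eps_i$, so they do not reveal the direction in which $F$ is skewed.
\end{Example}

The theory of the residual bootstrap begins with Freedman (1981). Bickel and Freedman (1983) proved that it is consistent for all contrasts if $p/n\to0$. They also showed that, when $p/n$ has a positive limit, it can fail for a suitable contrast even after the residuals are rescaled. Mammen (1989, 1993) treated M-estimators and other resampling schemes, again with $p/n\to0$. El Karoui and Purdom (2018) demonstrated how severe the failure is for $p/n\to\kappa\in(0,1)$. They proposed corrections, one of them by deconvolution, which are derived from a Gaussian or elliptical model for the rows of $X$, and they suggested that a universal bootstrap may be hard to obtain in this regime. Positive results beyond $p/n\to0$ concern particular statistics or designs: Richard (2014) treats $F$ and related tests, and Lopes (2014) treats designs of nearly low rank. Recently Liang and Ma (2026) proved variance consistency of a diffusion-based pairs bootstrap for strongly log-concave random designs and Gaussian errors, under a score approximation assumption. To our knowledge, $p/n\to0$ has remained the best condition known to suffice for all contrasts in all designs.

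Less is known about estimating $F$ itself when $p/n\not\to0$. Anscombe (1961) and McCullagh and Pregibon (1987) estimate skewness and kurtosis from residuals. For one-way layouts and repeated measurements, entire distributions are recovered by Kotlarski (1967), Li and Vuong (1998), and Hall and Yao (2003). The constant $1/2$ appears in sufficient conditions for two other problems, namely variance estimation under heteroscedasticity (Cattaneo, Jansson and Newey, 2018) and permutation tests for one coefficient (Wen, Wang and Wang, 2025).

Our procedure resembles the approach of H\"ormann, Kuenzer and Rice (2021) to conditional distributions in functional regression. They estimate the whole error law once, from the residuals, and then read off any feature of interest from the model with simulated errors. They analyse this by viewing the empirical law of the residuals as the law of a single residual $\hat\eps_K$ with a uniformly random index $K$, and they require that $\hat\eps_K-\eps_K\convP0$. In \eqref{mod} we have $E(\hat\eps_K-\eps_K)^2=\sigma^2p/n$, so that this leads back to $p/n\to0$. \emph{However, a randomly chosen residual need not be close to its error. It is enough that its law is a known function of $F$ which can be inverted, and we are free to draw $K$ from those indices for which inversion is easiest.}

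In this paper we show that the law of a residual with leverage below $1/2$ determines $F$, under a mild condition on $F$, unless the observation is asymptotically one of a pair as in Example~\ref{E:pairs}. If too few such residuals exist, a trace identity forces the $n-2p$ surplus degrees of freedom to lie in the sums of the nearly paired residuals. They may be spread there arbitrarily thinly, but one covariance statistic collects them and recovers the missing phase of the characteristic function. The resulting bootstrap is consistent for all designs if $n-2p\to\infty$, and this condition is necessary for any method. In this sense Example~\ref{E:pairs} is the worst design.

Section~\ref{s:main} describes the procedure and states the consistency results. Section~\ref{s:sharp} shows that the conditions on the dimension are exact. Section~\ref{s:examples} treats random designs, M-estimators and functional responses. The proofs follow the summary and the references.

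\section{Estimation procedure and consistency results}\label{s:main}

Let $\cF$ be the set of laws on $\R$ with mean zero and finite variance. For $G\in\cF$ we denote the variance by $\sigma_G^2$ and the characteristic function by $\varphi_G$. For a vector $c$ of any length, $G[c]$ is the law of $c'\xi$, where the $\xi_l$ are i.i.d.\ with law $G$. The standardized contrast
\[
v'(\hat\beta-\beta)\big/\big(v'(X'X)^{-1}v\big)^{1/2}
\]
has law $F[c]$ for a known unit vector $c$ in the column space of $X$. We write $\mathcal C_n$ for the set of these unit vectors.

We use the Mallows distance $d_2(F,G)=\inf\{E(\xi-\tilde\xi)^2\colon\xi\sim F,\tilde\xi\sim G\}^{1/2}$. Convergence in $d_2$ is equivalent to weak convergence together with convergence of second moments, and also to weak convergence together with uniform integrability of the squares. Coupling the coordinates independently gives
\begin{equation}\label{e:mallows}
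d_2(F[c],G[c])\le\|c\|\,d_2(F,G),\qquad F,G\in\cF .
\end{equation}
See Section~8 of Bickel and Freedman (1981) for these facts. Finally, put $[n]=\{1,\dots,n\}$ and
\[
D=n-2p,\qquad h_i=H_{ii},\qquad q_i=\max_{l\ne i}H_{il},\qquad \chi_n=\frac1n\sum_{i=1}^n\max_{l\ne i}|H_{il}| .
\]
The first step of the procedure uses the design only. Ties are always broken in favour of the smaller index.

\medskip
\noindent\underline{Algorithm 1, Screening of the design:}
\begin{enumerate}
\item If $D\chi_n<1$, set $I=[n]$, select no pairs, and stop.
\item Otherwise, among the indices with $h_i<1/2$, let $I$ consist of the $\lceil D/2\rceil$ with the smallest $q_i$. Put $q=\max_{i\in I}q_i$.
\item If $q<2/5$, select no pairs. Otherwise select all pairs $i<l$ in $[n]$ with $H_{il}\ge q$, and list them as $(i_k,l_k)$, $1\le k\le N$. With $e_i$ the standard basis vectors, put
\[
s_k=\frac{e_{i_k}+e_{l_k}}{\sqrt2},\qquad a_k=\frac{e_{i_k}-e_{l_k}}{\sqrt2},\qquad \Lambda=\sum_{k=1}^N\|Ms_k\|^2 .
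\]
\end{enumerate}
Lemma~\ref{l:design} below shows that step 2 is possible, that the pairs are disjoint, and that $\Lambda>0$.

If the errors had law $G$, then $\hat\eps_i$ would have the characteristic function
\[
\psi_{i,G}(t)=\prod_{l=1}^n\varphi_G(tM_{il}).
\]
Let $w$ be the standard normal law. We score $G$ on a residual drawn at random from a set $J\subset[n]$ by
\[
Q_J(G)=\frac1{|J|}\sum_{i\in J}\int\big|e^{\ii t\hat\eps_i}-\psi_{i,G}(t)\big|^2\,w(dt).
\]
If pairs were selected, let $z_k=s_k'\hat\eps$, $x_k=a_k'\hat\eps$, $\bar z=N^{-1}\sum_kz_k$, and
\begin{equation}\label{e:T}
T_n(t)=\frac1\Lambda\sum_{k=1}^N(z_k-\bar z)\cos(tx_k),\qquad
\tau_{n,G}(t)=\frac1\Lambda\sum_{k=1}^NE_G\big[z_k\cos(tx_k)\big],
\end{equation}
where $E_G$ is the expectation under errors with law $G$. If no pairs were selected, set $T_n=\tau_{n,G}=0$. Fix a sequence $G^{(1)},G^{(2)},\dots$ of finitely supported laws which is dense in $(\cF,d_2)$.

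\medskip
\noindent\underline{Algorithm 2, Calibrated residual bootstrap:}
\begin{enumerate}
\item Compute $\hat\eps$ and $\hat\sigma^2=\|\hat\eps\|^2/(n-p)$, and run Algorithm 1.
\item Put $m_n=\lceil|I|^{1/2}\rceil$. Let $\hat F_n$ minimize, over $G\in\{G^{(1)},\dots,G^{(m_n)}\}$,
\[
L_n(G)=|\sigma_G^2-\hat\sigma^2|+Q_{[n]}(G)+Q_I(G)+\int|T_n-\tau_{n,G}|\,dw .
\]
\item Generate bootstrap responses $X\hat\beta+\eps^*$, where the $\eps_i^*$ are i.i.d.\ with law $\hat F_n$. In particular, estimate $F[c]$ by $\hat F_n[c]$.
\end{enumerate}

The estimator $\hat F_n$ depends only on $H$ and $\hat\eps$, so its law is free of $\beta$. Matching observed statistics with their model-implied counterparts is the principle of indirect inference (Gouri\'eroux, Monfort and Renault, 1993). The difficulty lies in finding statistics that identify $F$ in every design. We need one of the following two conditions, the first on the errors and the second on the design.

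\begin{Assumption}\label{a:F}
Let $t_F=\inf\{t>0\colon\varphi_F(t)=0\}\in(0,\infty]$. No law other than $F$ has a characteristic function which agrees with $\varphi_F$ on $(-t_F,t_F)$.
\end{Assumption}

\begin{Assumption}\label{a:X}
$\limsup_np/n<1$ and $\chi_n\to0$.
\end{Assumption}

We write $\cF_*$ for the set of $F\in\cF$ that satisfy Assumption~\ref{a:F}. It contains all laws in $\cF$ whose characteristic function has no real zero, and hence the infinitely divisible ones, such as Student's $t$ with more than two degrees of freedom. It also contains all laws in $\cF$ which are determined by their moments, in particular the bounded ones. Assumption~\ref{a:X} holds whenever $p/n\to0$, since $\chi_n\le n^{-1}\sum_i h_i^{1/2}\le(p/n)^{1/2}$.

\begin{Theorem}\label{t:main1}
Suppose that Assumption~\ref{a:F} holds and that $n-2p\to\infty$. Then $d_2(\hat F_n,F)\convP0$ for every sequence of designs.
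\end{Theorem}

\begin{Theorem}\label{t:main2}
Suppose that Assumption~\ref{a:X} holds. Then $d_2(\hat F_n,F)\convP0$ for every $F\in\cF$.
\end{Theorem}

Theorem~\ref{t:main1} imposes no bound on the largest leverage or the condition number, and no moment beyond the second. The difference $n-2p$ may diverge arbitrarily slowly.

\begin{Corollary}\label{c:contrasts}
Under the conditions of either theorem,
\[
\sup_{\|c\|=1}d_2(\hat F_n[c],F[c])\convP0,
\]
where $c$ ranges over unit vectors of all lengths. If $F$ has no atoms, the same holds for the Kolmogorov distance. In that case the confidence interval for $v'\beta$ and the prediction interval for a new response $Y_0=x_0'\beta+\eps_0$, formed from the bootstrap quantiles of $v'(\hat\beta-\beta)$ and $Y_0-x_0'\hat\beta$, have coverage probabilities that converge to the nominal level uniformly in $v\ne0$, $x_0$ and $\beta$.
\end{Corollary}

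The next example explains the statistic $T_n$.

\begin{Example}[Nearly paired observations]
Arrange $n=2rb$ observations in $r$ blocks of $b$ pairs. Give each pair its own mean, subject to these means summing to zero in every block. Then $D=2r$. If $r,b\to\infty$, every residual converges in law to $(\eps_1-\eps_2)/2$, just as in Example~\ref{E:pairs}. The limit laws of single residuals therefore give $|\varphi_F|$ only. The information on the phase is carried by the $r$ block totals, each of which is asymptotically normal and only weakly dependent on any one pair. The statistic $T_n$ accumulates this dependence. Its normalization is $\Lambda=r$, which can be far smaller than the number $N=rb$ of pairs.
\end{Example}

\section{Necessity of the conditions on the dimension}\label{s:sharp}

Let $\mathcal E\subset\cF$. We say that the contrast laws are \emph{estimable over $\mathcal E$} along $(X_n)$ if there are estimators $\hat P_{n,c}$, $c\in\mathcal C_n$, with the following property. For every $F\in\mathcal E$ and all sequences $\beta_n\in\R^{p_n}$ and $c_n\in\mathcal C_n$, the L\'evy distance between $\hat P_{n,c_n}$ and $F[c_n]$ tends to zero in probability. The estimators may be arbitrary, possibly randomized, functions of $(X,Y)$. This covers every form of bootstrap or subsampling.

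\begin{Theorem}\label{t:sharp}
Let $1\le p_n<n$ be given.
\begin{enumerate}[(a)]
\item The contrast laws are estimable over $\cF_*$ along every sequence of $n\times p_n$ designs if and only if $n-2p_n\to\infty$.
\item The contrast laws are estimable over $\cF$ along every sequence of $n\times p_n$ designs if and only if $p_n/n\to0$.
\end{enumerate}
In both cases Algorithm 2 is consistent when the condition holds. When it fails, there are one-way layouts and two fixed error laws for which no method is consistent.
\end{Theorem}

Part (b) shows that a restriction such as Assumption~\ref{a:F} cannot be avoided in Theorem~\ref{t:main1}. The two laws used in its proof differ by a phase shift beyond a gap in the support of the characteristic function. This device is known from the reconstruction of a function from its higher order correlations; see Jaming and Kolountzakis (2003).

\begin{Remark}
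There is a heuristic reason for the quantity $n-2p$. If two disjoint sets of $p$ rows of $X$ are nonsingular, each of the other $n-2p$ responses has two prediction errors which share exactly one $\eps_i$. This is the setting of Kotlarski's lemma. It does not give a proof, because the two square systems can be arbitrarily ill conditioned.
\end{Remark}

\section{Some further examples and applications}\label{s:examples}

We begin with random designs. The next result shows that Algorithm 2 covers the whole range $\kappa\in(0,1)$ for designs of the kind studied by El Karoui and Purdom (2018), without knowledge of their distribution.

\begin{Proposition}\label{p:random}
Let $X=Z\Sigma^{1/2}$, where $\Sigma$ is positive definite and the rows $Z_1',\dots,Z_n'$ of $Z$ are i.i.d.\ and independent of $\eps$. Suppose that $\limsup p/n<1$ and that, for constants $C,c_0>0$,
\[
\sup_{\|v\|=1}E|v'Z_1|^3\le C,\qquad P\Big(\lambda_{\min}\Big(\sum_{l=2}^nZ_lZ_l'\Big)\ge c_0n\Big)\to1 .
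\]
Then $\chi_n\convP0$, and $d_2(\hat F_n,F)\convP0$ for every $F\in\cF$.
\end{Proposition}

If $Z$ has i.i.d.\ standardized entries from a fixed law with finite fourth moment and $p/n\to\kappa\in(0,1)$, then $\lambda_{\min}(Z'Z)/n\to(1-\sqrt\kappa)^2$ by Bai and Yin (1993), and the conditions hold. They continue to hold if the rows are multiplied by independent, identically distributed factors which are bounded away from zero and have a finite third moment.

Next consider the M-estimator $\hat\beta_\rho$ which minimizes $\sum_i\rho(Y_i-(Xb)_i)$ over $b\in\R^p$. We assume that $\rho\in C^2$ and $0<\rho_-\le\rho''\le\rho_+<\infty$. Such curvature bounds are also used in the fixed design theory of Lei, Bickel and El Karoui (2018). Let $P_{v,G}$ be the law of $v'(\hat\beta_\rho-\beta)/(v'(X'X)^{-1}v)^{1/2}$ under errors with law $G$.

\begin{Corollary}\label{c:M}
Let $\nu$ be a law on the unit sphere of $\R^p$ with $\int vv'\,\nu(dv)=\mathrm{Id}/p$. Then
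\[
\int d_2^2(P_{v,\hat F_n},P_{v,F})\,\nu(dv)\le\frac{\rho_+}{\rho_-}\,\frac np\,\frac{\lambda_{\max}(X'X)}{\lambda_{\min}(X'X)}\,d_2^2(\hat F_n,F).
\]
\end{Corollary}

Suppose that $n/p$ and the condition number are bounded and that one of our theorems applies. With $\nu$ uniform on the coordinate vectors, the bootstrap is then consistent for all but a vanishing fraction of the coordinates of $\hat\beta_\rho$. If in Proposition~\ref{p:random} the rows of $Z$ are spherically symmetric, $n/p$ is bounded, and the condition number of $Z'Z$ is bounded in probability, then it is consistent for \emph{every} deterministic sequence of contrasts. Indeed, we may reparametrize so that $X=Z$. Multiplying $Z$ on the right by an independent uniform rotation changes neither its law nor $\hat F_n$, and it turns a fixed direction into a uniform one.

Finally, the threshold does not change when the responses are curves.

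\begin{Corollary}\label{c:fun}
In \eqref{mod}, let the $Y_i$, the $\eps_i$ and the components of $\beta$ take values in a separable Hilbert space, with $E\eps_1=0$ and $E\|\eps_1\|^2<\infty$. Suppose either that Assumption~\ref{a:X} holds, or that $n-2p\to\infty$ and the law of every projection $\langle\eps_1,v\rangle$ is in $\cF_*$. Then there is an estimator $\hat F_n$ with mean zero such that $d_2(\hat F_n,F)\convP0$, and hence $\sup_{\|c\|=1}d_2(\hat F_n[c],F[c])\convP0$.
\end{Corollary}

\section{Summary}

We determined the dimensions for which the laws of all least squares contrasts can be estimated without assumptions on the design. The exact condition is $n-2p\to\infty$ over $\cF_*$, and $p/n\to0$ over all errors with finite variance. One calibrated residual bootstrap attains both thresholds, and it remains consistent up to $\limsup p/n<1$ for the usual random designs. The results concern consistency. We have not studied rates of convergence or numerical performance, and the statement on M-estimators is limited to strongly convex losses.

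\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt \parsep=1pt}
\item Anscombe, F.~J. (1961). Examination of residuals. \emph{Proc. Fourth Berkeley Symp.} 1, 1--36.
\item Bai, Z.~D. and Yin, Y.~Q. (1993). Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. \emph{Ann. Probab.} 21, 1275--1294.
\item Bickel, P.~J. and Freedman, D.~A. (1981). Some asymptotic theory for the bootstrap. \emph{Ann. Statist.} 9, 1196--1217.
\item Bickel, P.~J. and Freedman, D.~A. (1983). Bootstrapping regression models with many parameters. In \emph{A Festschrift for Erich L. Lehmann}, 28--48. Wadsworth.
\item Cattaneo, M.~D., Jansson, M. and Newey, W.~K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} 113, 1350--1361.
\item El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.} 19. Preprint version: arXiv:1608.00696.
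\item Freedman, D.~A. (1981). Bootstrapping regression models. \emph{Ann. Statist.} 9, 1218--1228.
\item Gouri\'eroux, C., Monfort, A. and Renault, E. (1993). Indirect inference. \emph{J. Appl. Econometrics} 8, S85--S118.
\item Hall, P. and Yao, Q. (2003). Inference in components of variance models with low replication. \emph{Ann. Statist.} 31, 414--441.
\item H\"ormann, S., Kuenzer, T. and Rice, G. (2021). Estimating the conditional distribution in functional regression problems. arXiv:2105.01412.
\item Jaming, P. and Kolountzakis, M.~N. (2003). Reconstruction of functions from their triple correlations. \emph{New York J. Math.} 9, 149--164.
\item Kagan, A.~M., Linnik, Yu.~V. and Rao, C.~R. (1973). \emph{Characterization Problems in Mathematical Statistics}. Wiley.
\item Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. \emph{Pacific J. Math.} 20, 69--76.
\item Lei, L., Bickel, P.~J. and El Karoui, N. (2018). Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields} 172, 983--1079.
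\item Li, T. and Vuong, Q. (1998). Nonparametric estimation of the measurement error model using multiple indicators. \emph{J. Multivariate Anal.} 65, 139--165.
\item Liang, C. and Ma, W. (2026). Diffusion bootstrap for high-dimensional linear models. arXiv:2607.24324.
\item Lopes, M.~E. (2014). A residual bootstrap for high-dimensional regression with near low-rank designs. \emph{Adv. Neural Inf. Process. Syst.} 27.
\item Mammen, E. (1989). Asymptotics with increasing dimension for robust regression with applications to the bootstrap. \emph{Ann. Statist.} 17, 382--400.
\item Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. \emph{Ann. Statist.} 21, 255--285.
\item McCullagh, P. and Pregibon, D. (1987). $k$-statistics and dispersion effects in regression. \emph{Ann. Statist.} 15, 202--219.
\item Neyman, J. and Scott, E.~L. (1948). Consistent estimates based on partially consistent observations. \emph{Econometrica} 16, 1--32.
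\item Richard, P. (2014). Bootstrap tests in linear models with many regressors. Working Paper 14-06, Universit\'e de Sherbrooke.
\item Steele, J.~M. (1986). An Efron--Stein inequality for nonsymmetric statistics. \emph{Ann. Statist.} 14, 753--758.
\item Wen, K., Wang, T. and Wang, Y. (2025). Residual permutation test for regression coefficient testing. \emph{Ann. Statist.} 53.
\end{list}}

\section{Proofs}\label{s:proofs}

Constants $C$ may depend on the error law and on their subscripts, but never on $n$ or the design. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable. We use the Efron--Stein inequality (Steele, 1986): if $f$ is a square integrable function of independent variables, and $f^{(l)}$ is obtained by replacing the $l$th variable with an independent copy, then $E|f-Ef|^2\le\frac12\sum_lE|f-f^{(l)}|^2$.

The lack of higher moments is handled by truncation. Let the $\xi_l$ be i.i.d.\ with law $G\in\cF$, and let $\eta>0$. Put $\xi^\circ_l=\xi_l\mathbf 1\{|\xi_l|\le B\}-E\xi_l\mathbf 1\{|\xi_l|\le B\}$, with $B$ so large that $\|\xi_l-\xi_l^\circ\|_2\le\eta$. For every vector $c$,
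\begin{equation}\label{e:trunc}
\|c'(\xi-\xi^\circ)\|_2\le\eta\|c\|,\qquad\|c'\xi^\circ\|_2\le\sigma_G\|c\|,\qquad E(c'\xi^\circ)^4\le C_\eta\|c\|^4 .
\end{equation}
Thus the variables $c'\xi$, $\|c\|\le1$, lie within $\eta$ in $L^2$ of a family which is bounded in $L^4$. As $\eta$ is arbitrary, for each fixed $G$,
\begin{equation}\label{e:UI}
\big\{(c'\xi)(\tilde c'\xi)\colon\|c\|,\|\tilde c\|\le1\big\}\quad\text{is uniformly integrable.}
\end{equation}

The first lemma is a law of large numbers for the residual with a random index. Let
\[
\bar Q_J(G)=\frac1{|J|}\sum_{i\in J}\int|\psi_{i,G}-\psi_{i,F}|^2\,dw .
\]

\begin{Lemma}\label{l:lln}
If $J=J_n$ is deterministic and $m_n/|J|\to0$, then
\[
\max_{j\le m_n}\big|Q_J(G^{(j)})-Q_J(F)-\bar Q_J(G^{(j)})\big|\convP0 .
\]
If $n-p\to\infty$, then $\hat\sigma^2\convP\sigma^2$.
\end{Lemma}

\begin{proof}
The expression inside the modulus equals $2\,\mathrm{Re}\int V_j\,dw$, where
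\[
V_j(t)=\frac1{|J|}\sum_{i\in J}v_{ij}(t)\big(e^{\ii t\hat\eps_i}-Ee^{\ii t\hat\eps_i}\big),\qquad v_{ij}=\overline{\psi_{i,F}-\psi_{i,G^{(j)}}},\quad|v_{ij}|\le2 .
\]
Define $V_j^\circ$ in the same way with $M\eps^\circ$ in place of $\hat\eps$. By \eqref{e:trunc}, $E\max_j|V_j(t)-V_j^\circ(t)|\le4|t|\eta$.

Fix $j$ and $t$, and put $u_i=v_{ij}(t)\exp(\ii t(M\eps^\circ)_i)\mathbf 1\{i\in J\}$. Replacing $\eps_l$ by a copy shifts $(M\eps^\circ)_i$ by $\delta M_{il}$, where $|\delta|\le2B$. By Taylor's formula, $\sum_iu_i$ changes by at most
\[
|t\delta|\,|(Mu)_l|+t^2\delta^2\sum_{i\in J}M_{il}^2 .
\]
We have $\sum_l|(Mu)_l|^2\le4|J|$. Also $\sum_l(\sum_{i\in J}M_{il}^2)^2\le\sum_l\sum_{i\in J}M_{il}^2\le|J|$. The Efron--Stein inequality gives $E|V_j^\circ(t)|^2\le C_\eta(t^2+t^4)/|J|$. Therefore
\[
E\max_{j\le m_n}|V_j(t)|\le4|t|\eta+C_\eta(|t|+t^2)(m_n/|J|)^{1/2}.
\]
We integrate with respect to $w$, and let $n\to\infty$ and then $\eta\to0$.

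For the second claim, the quadratic form $\|M\eps^\circ\|^2$ has mean $(n-p)\|\eps_1^\circ\|_2^2$ and variance at most $C_\eta\sum_{i,l}M_{il}^2=C_\eta(n-p)$. Moreover $|\,\|\eps_1^\circ\|_2-\sigma|\le\eta$ and $E\|M(\eps-\eps^\circ)\|^2\le\eta^2(n-p)$. The claim follows from the triangle inequality.
\end{proof}

For the selected pairs we put
\[
\alpha_k=\|Ms_k\|^2,\qquad\gamma_k=\|Ha_k\|^2,\qquad\theta_k=s_k'Ma_k=-s_k'Ha_k .
\]
All three vanish in Example~\ref{E:pairs}. The components of $Ms_k$ along $s_k$ and $a_k$ are $\alpha_k$ and $\theta_k$, so that $\alpha_k^2+\theta_k^2\le\alpha_k$.

\begin{Lemma}\label{l:design}
Suppose that $D\chi_n\ge1$. Then $D\ge2$, at least $D$ indices have $h_i<1/2$, and $q\le1/2$. If $q\ge2/5$, the selected pairs are disjoint, and
\[
\alpha_k+\gamma_k\le1-2q,\qquad\sum_k(\alpha_k-\gamma_k)\ge\frac{D-1}4 .
\]
In particular $\Lambda\ge(D-1)/4$, $\sum_k\gamma_k\le\Lambda$ and $\sum_k(\alpha_k\gamma_k)^{1/2}\le\Lambda$.
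\end{Lemma}

\begin{proof}
Since $H$ is an orthogonal projection of rank $p$,
\begin{equation}\label{e:hat}
\sum_{l\ne i}H_{il}^2=h_i(1-h_i)\le\frac14,\qquad\sum_{i=1}^n(1-2h_i)=D .
\end{equation}
The first relation gives $\chi_n\le1/2$ and $q\le1/2$. As $2(2/5)^2>1/4$, it also shows that no index lies in two selected pairs. The terms of the second sum are at most one, so at least $D$ of them are positive.

For a selected pair $(i,l)$ we have $\alpha_k=1-(h_i+h_l)/2-H_{il}$ and $\gamma_k=(h_i+h_l)/2-H_{il}$. Hence
\[
\alpha_k+\gamma_k=1-2H_{il}\le1-2q,\qquad2(\alpha_k-\gamma_k)=(1-2h_i)+(1-2h_l).
\]
An index $i\notin I$ with $h_i<1/2$ has $q_i\ge q$ and so belongs to a selected pair. The unpaired indices therefore contribute at most $|I|\le(D+1)/2$ to the second sum in \eqref{e:hat}. This gives $D\le2\sum_k(\alpha_k-\gamma_k)+(D+1)/2$. The last bound of the lemma is the Cauchy--Schwarz inequality.
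\end{proof}

The next two lemmas concern those $n$ for which pairs are selected. Put $S_k=s_k'\eps$, $A_k=a_k'\eps$ and $y_k=a_k'H\eps$. Then $x_k=A_k-y_k$, and
\begin{equation}\label{e:zy}
z_k=\alpha_kS_k+\theta_kA_k+\zeta_k,\qquad y_k=\gamma_kA_k-\theta_kS_k+\tilde\zeta_k,
\end{equation}
where $\zeta_k$ and $\tilde\zeta_k$ are linear in the errors outside pair $k$. The coefficient vectors of $z_k$ and $y_k$ have squared norms $\alpha_k$ and $\gamma_k$. The $(S_k,A_k)$ are independent copies of a vector $(S,A)$, and exchanging the two errors shows that $(S,A)$ and $(S,-A)$ have the same law. Define
\begin{equation}\label{e:Psi}
\Psi_G(t)=E_G[S\cos(tA)]=E_G\big[Se^{\ii tA}\big]=\sqrt2\,\mathrm{Im}\Big(\varphi_G'(t/\sqrt2)\,\overline{\varphi_G(t/\sqrt2)}\Big).
\end{equation}
This function is continuously differentiable, with $\Psi_G'(t)=-E_G[SA\sin(tA)]$. Recovering a phase from such a mixed expectation is an idea familiar from Kotlarski's identity. Finally, let
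\[
R_k(y)=\cos(t(A_k-y))-\cos(tA_k),
\]
so that $R_k(0)=0$, $|R_k'|\le|t|$ and $|R_k''|\le t^2$.

\begin{Lemma}\label{l:mean}
Let $G\in\cF$ and $t\in\R$.
\begin{enumerate}[(a)]
\item $|\tau_{n,G}(t)|\le\sigma_G+|t|\sigma_G^2$.
\item If $G_n\in\cF$ and $d_2(G_n,G)\to0$, then $\tau_{n,G_n}(t)-\tau_{n,G}(t)\to0$.
\item If $q\to1/2$, then $\tau_{n,G}(t)-\Psi_G(t)-\omega_nt\Psi_G'(t)\to0$, where $\omega_n=\Lambda^{-1}\sum_k\theta_k^2\in[0,1]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $R_k(y_k)=ty_kU_k$, where $U_k=\int_0^1\sin(t(A_k-uy_k))\,du$. By \eqref{e:zy} and symmetry, $E_G[z_k\cos(tA_k)]=\alpha_k\Psi_G(t)$. Hence
\begin{equation}\label{e:tau}
\tau_{n,G}(t)=\Psi_G(t)+\frac t\Lambda\sum_kE_G[z_ky_kU_k].
\end{equation}
Since $|U_k|\le1$ and $E_G|z_ky_k|\le\sigma_G^2(\alpha_k\gamma_k)^{1/2}$, part (a) follows from Lemma~\ref{l:design}.

For (b), couple errors with laws $G$ and $G_n$ optimally and independently across coordinates, and mark the variables belonging to $G_n$ with a star. Write $\delta_n=d_2(G_n,G)$. Then $|\Psi_{G_n}(t)-\Psi_G(t)|\le(1+|t|\sigma_G)\delta_n$, and
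\[
E|z_k^*y_k^*U_k^*-z_ky_kU_k|\le(\alpha_k\gamma_k)^{1/2}(\sigma_G+\sigma_{G_n})\delta_n+E\big[|z_ky_k|\,|U_k^*-U_k|\big].
\]
Here $|U_k^*-U_k|\le2$ and $\|U_k^*-U_k\|_2\le2|t|\delta_n$. By \eqref{e:UI}, the last expectation is at most $(\alpha_k\gamma_k)^{1/2}\,o(1)$, uniformly in $k$. Now sum over $k$ and use Lemma~\ref{l:design}.

For (c), Lemma~\ref{l:design} gives $\max_k\gamma_k\to0$. Since $|U_k-\sin(tA_k)|\le\min(2,|ty_k|)$, the same use of \eqref{e:UI} shows that replacing $U_k$ by $\sin(tA_k)$ changes \eqref{e:tau} by $o(1)$. By symmetry, $\sin(tA)$, $S^2\sin(tA)$ and $A^2\sin(tA)$ have mean zero. The vector $(\zeta_k,\tilde\zeta_k)$ is centered and independent of $(S_k,A_k)$. So \eqref{e:zy} yields
\[
E_G[z_ky_k\sin(tA_k)]=(\alpha_k\gamma_k-\theta_k^2)E_G[SA\sin(tA)]=(\theta_k^2-\alpha_k\gamma_k)\Psi_G'(t).
\]
It remains to note that $\Lambda^{-1}\sum_k\alpha_k\gamma_k\le\max_k\gamma_k\to0$.
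\end{proof}

\begin{Lemma}\label{l:conc}
If $\Lambda\to\infty$, then $E\int|T_n-\tau_{n,F}|\,dw\to0$.
\end{Lemma}

\begin{proof}
Fix $t$ and let $W_k=\cos(tA_k)-E\cos(tA_k)$. These variables are independent and centered, with $|W_k|\le2$ and $EW_k^2\le1$. We have $\Lambda T_n(t)=f_1+f_2-f_3$, where
\[
f_1=\sum_kz_kW_k,\qquad f_2=\sum_kz_kR_k(y_k),\qquad f_3=\bar z\sum_k\big(W_k+R_k(y_k)\big).
\]
Since $Ez_k=0$, we also have $E(f_1+f_2)=\Lambda\tau_{n,F}(t)$. We bound the three terms in terms of $\Lambda$, without reference to $N$.

\emph{The term $f_3$.} The $s_k$ are orthonormal, so $\|\bar z\|_2\le\sigma N^{-1/2}$. Further, $\|\sum_kW_k\|_2\le N^{1/2}$ and $\|\sum_kR_k(y_k)\|_2\le|t|\sigma\sum_k\gamma_k^{1/2}\le|t|\sigma(N\Lambda)^{1/2}$. Hence $E|f_3|\le\sigma+|t|\sigma^2\Lambda^{1/2}$.

\emph{The term $f_1$.} The variables $(\alpha_kS_k+\theta_kA_k)W_k$ are independent, with variances at most $4\sigma^2(\alpha_k^2+\theta_k^2)\le4\sigma^2\alpha_k$. For the remaining part, $E(\zeta_kW_k)^2\le\sigma^2\alpha_k$. Let $\zeta_{kj}$ be the part of $\zeta_k$ which involves the errors of pair $j$. For $j\ne k$, independence and centering give
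\[
|E[\zeta_kW_k\zeta_jW_j]|=|E[\zeta_{kj}W_j]\,E[\zeta_{jk}W_k]|\le\tfrac12\big(E\zeta_{kj}^2+E\zeta_{jk}^2\big).
\]
As $\sum_jE\zeta_{kj}^2\le\sigma^2\alpha_k$, we get $E(\sum_k\zeta_kW_k)^2\le2\sigma^2\Lambda$. Thus $\var f_1\le12\sigma^2\Lambda$.

\emph{The term $f_2$.} Let $z_k^\circ=s_k'M\eps^\circ$, $y_k^\circ=a_k'H\eps^\circ$ and $f_2^\circ=\sum_kz_k^\circ R_k(y_k^\circ)$. The variable $A_k$ inside $R_k$ is not truncated. By \eqref{e:trunc} and Lemma~\ref{l:design},
\begin{equation}\label{e:f2}
E|f_2-f_2^\circ|\le|t|\sum_kE\big[|z_k-z_k^\circ|\,|y_k|+|z_k^\circ|\,|y_k-y_k^\circ|\big]\le2|t|\sigma\eta\Lambda .
\end{equation}
Put $u_{kl}=(Ms_k)_l$ and $v_{kl}=(Ha_k)_l$. The matrices $(u_{kl})$ and $(v_{kl})$ have operator norm at most one. Replacing $\eps_l$ by a copy shifts $z_k^\circ$ by $\delta u_{kl}$ and $y_k^\circ$ by $\delta v_{kl}$, where $|\delta|\le2B$. If we first keep the $A_k$ fixed, then by Taylor's formula $f_2^\circ$ changes by at most
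\[
C_{\eta,t}\bigg(\Big|\sum_ku_{kl}R_k(y_k^\circ)\Big|+\Big|\sum_kv_{kl}z_k^\circ R_k'(y_k^\circ)\Big|+\sum_k|z_k^\circ|v_{kl}^2+\sum_k|u_{kl}v_{kl}|\bigg).
\]
Square each of the four terms and sum over $l$. By the operator norm bound, the first two give at most $t^2\sum_k(y_k^\circ)^2$ and $t^2\sum_k(z_k^\circ)^2$. The rows and columns of $(v_{kl})$ have norm at most one, so by the Cauchy--Schwarz inequality the last two give at most $\sum_k(z_k^\circ)^2$ and $\sum_{k,l}u_{kl}^2=\Lambda$. All four have expectation at most $C_t\Lambda$.

It remains to update $A_k$ for the pair containing $l$, if there is one. This changes $f_2^\circ$ by at most $2|t|\,|z_k^\circ y_k^\circ|$, evaluated at the updated errors. By \eqref{e:trunc} the second moment of this change is at most $C_{\eta,t}\alpha_k\gamma_k\le C_{\eta,t}\alpha_k$, and each pair occurs for two values of $l$. The Efron--Stein inequality now gives $\var f_2^\circ\le C_{\eta,t}\Lambda$.

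Together with \eqref{e:f2}, these bounds show that $\limsup E|T_n(t)-\tau_{n,F}(t)|\le4|t|\sigma\eta$ for every $\eta>0$. They also show, using $E|f_2|\le|t|\sigma^2\Lambda$ and $\Lambda\ge1/4$, that $E|T_n(t)-\tau_{n,F}(t)|\le C(1+|t|)$. Dominated convergence completes the proof.
\end{proof}

The deterministic counterpart of the criterion $L_n$ is
\[
\Delta_n(G)=|\sigma_G^2-\sigma^2|+\bar Q_{[n]}(G)+\bar Q_I(G)+\int|\tau_{n,G}-\tau_{n,F}|\,dw .
\]

\begin{Lemma}\label{l:crit}
If $D\to\infty$, or if Assumption~\ref{a:X} holds, then $\Delta_n(\hat F_n)\convP0$ for every $F\in\cF$.
\end{Lemma}

\begin{proof}
In both cases $n-p\to\infty$, and $D\to\infty$ along those $n$ with $D\chi_n\ge1$. Hence $|I|\to\infty$, $m_n\to\infty$ and $m_n/|I|\to0$. By Lemma~\ref{l:design}, $\Lambda\to\infty$ along those $n$ for which pairs are selected. Lemmas~\ref{l:lln} and \ref{l:conc} give
\[
\max_{j\le m_n}\big|L_n(G^{(j)})-Q_{[n]}(F)-Q_I(F)-\Delta_n(G^{(j)})\big|\convP0 .
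\]
So $\Delta_n(\hat F_n)\le\Delta_n(G_n)+o_P(1)$, where $G_n$ is the law closest to $F$ among $G^{(1)},\dots,G^{(m_n)}$. By density, $d_2(G_n,F)\to0$. By \eqref{e:mallows}, $|\psi_{i,G_n}(t)-\psi_{i,F}(t)|\le|t|\,d_2(G_n,F)$ for all $i$. With Lemma~\ref{l:mean}(a),(b) and dominated convergence, this gives $\Delta_n(G_n)\to0$.
\end{proof}

We now turn to identification.

\begin{Lemma}\label{l:prod}
Let $b_n=(b_{n,l})_{l\ge0}$ be finitely supported, with $\|b_n\|\le1$ and $|b_{n,1}|\ge|b_{n,2}|\ge\cdots$. Suppose that $b_{n,l}\to b_l^\infty$ for each $l$, and that $\|b_n\|^2\to v+\sum_l(b_l^\infty)^2$. Then $v\ge0$, and for each $G\in\cF$ the laws $G[b_n]$ converge in $d_2$ to the law with characteristic function
\[
e^{-v\sigma_G^2t^2/2}\prod_{l\ge0}\varphi_G(tb_l^\infty).
\]
\end{Lemma}

\begin{proof}
Fatou's lemma gives $v\ge0$. We have $|b_{n,l}|\le l^{-1/2}$ for $l\ge1$, and $\log\varphi_G(x)=-\sigma_G^2x^2/2+o(x^2)$ as $x\to0$. Hence, for fixed $t$ and uniformly in $n$,
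\[
\prod_{l>L}\varphi_G(tb_{n,l})=\exp\Big(-\frac{\sigma_G^2t^2}2\sum_{l>L}b_{n,l}^2+o(1)\Big),\qquad L\to\infty .
\]
Letting $n\to\infty$ and then $L\to\infty$ shows that the characteristic functions converge as claimed. By \eqref{e:UI} the laws are tight and converge in $d_2$.
\end{proof}

\begin{Lemma}\label{l:one}
Let $G_n\in\cF$ and $i=i_n$ satisfy $\sigma_{G_n}^2\to\sigma^2$, $\liminf M_{ii}>0$ and $\int|\psi_{i,G_n}-\psi_{i,F}|^2dw\to0$. Let $r_{n,1},r_{n,2},\dots$ be the ratios $M_{il}/M_{ii}$, $l\ne i$, ordered by decreasing modulus and followed by zeros. Then there is a subsequence along which $M_{ii}\to\mu$, $r_{n,l}\to r_l$ for all $l$, and $d_2(G_n,G)\to0$. Here $\sum_lr_l^2\le(1-\mu)/\mu$, the law $G\in\cF$ has variance $\sigma^2$, and
\begin{equation}\label{e:fe}
\varphi_G(t)\prod_{l\ge1}\varphi_G(r_lt)=\varphi_F(t)\prod_{l\ge1}\varphi_F(r_lt),\qquad t\in\R .
\end{equation}
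\end{Lemma}

\begin{proof}
Let $b_n=M_{ii}(1,r_{n,1},r_{n,2},\dots)$ be the reordered $i$th row of $M$. Then $\|b_n\|^2=M_{ii}$, that is, $\sum_lr_{n,l}^2=(1-M_{ii})/M_{ii}$. A diagonal argument gives $\mu$ and the $r_l$, and Fatou's lemma gives the bound on $\sum_lr_l^2$. By Lemma~\ref{l:prod}, $F[b_n]$ converges in $d_2$ to a law $P_\infty$, whose second moment is $\sigma^2\mu$.

The functions $\psi_{i,G_n}-\psi_{i,F}$ are uniformly Lipschitz and tend to zero in $L^2(w)$, so they tend to zero pointwise. Thus $G_n[b_n]\to P_\infty$ weakly. The second moments $\sigma_{G_n}^2M_{ii}$ converge to that of $P_\infty$. Hence the variables $(b_n'\xi_n)^2$ are uniformly integrable, where the $\xi_{n,l}$ are i.i.d.\ with law $G_n$. By Jensen's inequality,
\[
M_{ii}^2\,\xi_{n,0}^2=\big(E[b_n'\xi_n\mid\xi_{n,0}]\big)^2\le E\big[(b_n'\xi_n)^2\mid\xi_{n,0}\big],
\]
so the $\xi_{n,0}^2$ are uniformly integrable too. Along a further subsequence, $G_n$ therefore converges in $d_2$ to some $G\in\cF$ with variance $\sigma^2$. By \eqref{e:mallows}, $G[b_n]\to P_\infty$. We apply Lemma~\ref{l:prod} to $G$ and to $F$, cancel the common Gaussian factor, and replace $t$ by $t/\mu$. This gives \eqref{e:fe}.
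\end{proof}

By Lemma~\ref{l:crit}, every subsequence has a further subsequence along which $\Delta_n(\hat F_n)\to0$ almost surely. For Theorems~\ref{t:main1} and \ref{t:main2} it therefore suffices to prove the following deterministic claim.
\begin{quote}
$(*)$ If $G_n\in\cF$ and $\Delta_n(G_n)\to0$ along a subsequence, then $d_2(G_n,F)\to0$ along a further subsequence.
\end{quote}
We pass to subsequences below without changing the notation.

\medskip
\noindent\textbf{Proof of Theorem~\ref{t:main2}.} Choose $c_0>0$ such that $n^{-1}\sum_iM_{ii}=1-p/n\ge2c_0$ for large $n$. Then at least $c_0n$ indices have $M_{ii}\ge c_0$. Among them there is an $i=i_n$ with
\[
\int|\psi_{i,G_n}-\psi_{i,F}|^2dw+\max_{l\ne i}|H_{il}|\le\frac{\bar Q_{[n]}(G_n)+\chi_n}{c_0}\to0 .
\]
Lemma~\ref{l:one} applies, and all $r_l$ vanish. So \eqref{e:fe} says that $G=F$, which proves $(*)$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{t:main1}.} We again prove $(*)$. Along a subsequence with $D\chi_n<1$ we have $\chi_n\to0$ and eventually $p/n<1/2$, so the preceding proof applies. We may thus assume that $D\chi_n\ge1$ throughout.

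Choose $i=i_n\in I$ with $\int|\psi_{i,G_n}-\psi_{i,F}|^2dw\le\bar Q_I(G_n)\to0$. Since $M_{ii}>1/2$, Lemma~\ref{l:one} applies with $\mu\ge1/2$, and so $\sum_lr_l^2\le1$. By Assumption~\ref{a:F} it is enough to show that $\varphi_G=\varphi_F$ on $(-t_F,t_F)$.

On this interval the right side of \eqref{e:fe} is an absolutely convergent product of nonzero factors. Hence $\varphi_G$ has no zero there. Let $\ell=\log(\varphi_G/\varphi_F)$ be the continuous branch with $\ell(0)=0$. As $F$ and $G$ have the same mean and variance, the function $g(t)=\ell(t)/t^2$, $g(0)=0$, is continuous. The function $\ell(t)+\sum_l\ell(r_lt)$ is continuous, vanishes at zero, and takes values in $2\pi\ii\mathbb Z$ by \eqref{e:fe}. It follows that
\begin{equation}\label{e:g}
g(t)=-\sum_{l\ge1}r_l^2\,g(r_lt),\qquad|t|<t_F .
\end{equation}

\emph{Case 1: $|r_1|<1$.} We use a maximum principle of the kind used for identically distributed linear forms (Kagan, Linnik and Rao, 1973). Let $T<t_F$ and suppose that $\max_{[-T,T]}|g|>0$. Let $t_0$ be a maximizer of smallest modulus. Then $t_0\ne0$, and $|g(r_lt_0)|<|g(t_0)|$ for all $l$. Since $\sum_lr_l^2\le1$, this contradicts \eqref{e:g}. So $g=0$.

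\emph{Case 2: $r_1=1$.} All other $r_l$ vanish, and \eqref{e:g} reads $g=-g$.

\emph{Case 3: $r_1=-1$.} All other $r_l$ vanish, and \eqref{e:fe} gives
\begin{equation}\label{e:modulus}
|\varphi_G|^2=|\varphi_F|^2 .
\end{equation}
Moreover $1\le(1-\mu)/\mu$ forces $\mu=1/2$. Since $H_{il}=-M_{il}$ for $l\ne i$, and $i\in I$, we get
\[
1/2\ge q\ge q_i\ge-M_{ii}\,r_{n,1}\to1/2 .
\]
So pairs are selected for large $n$, and $q\to1/2$. We may assume that $\omega_n\to\omega\in[0,1]$. Put $\Phi=\Psi_G-\Psi_F$. By Lemma~\ref{l:mean}(b),(c),
\[
\tau_{n,G_n}(t)-\tau_{n,F}(t)\to\Phi(t)+\omega t\Phi'(t),\qquad t\in\R .
\]
The left side tends to zero in $L^1(w)$ because $\Delta_n(G_n)\to0$. By Fatou's lemma and continuity, $\Phi(t)+\omega t\Phi'(t)=0$ for all $t$. If $\omega=0$, then $\Phi=0$. If $\omega>0$, then $t^{1/\omega}\Phi(t)$ is constant on $(0,\infty)$ and tends to zero as $t\downarrow0$. As $\Phi$ is even, again $\Phi=0$.

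By \eqref{e:Psi}, the functions $\varphi_G'\overline{\varphi_G}$ and $\varphi_F'\overline{\varphi_F}$ thus have the same imaginary part. Differentiating \eqref{e:modulus} shows that they have the same real part. Dividing by \eqref{e:modulus} gives $\varphi_G'/\varphi_G=\varphi_F'/\varphi_F$ on $(-t_F,t_F)$. Hence $\ell=0$ there, and the proof is complete. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{t:sharp}.} Sufficiency follows from Theorems~\ref{t:main1} and \ref{t:main2} and \eqref{e:mallows}, since the L\'evy distance is at most $d_2^{2/3}$.

For necessity we begin with a reduction. Suppose that there are two error laws $F_0,F_1$ and a constant $c_0>0$ such that, along a subsequence,
\begin{enumerate}[(i)]
\item the laws of $M\eps$ under $F_0$ and $F_1$ are at total variation distance at most $1-c_0$;
\item $F_0[c_n]$ and $F_1[c_n]$ are at L\'evy distance at least $c_0$ for some $c_n\in\mathcal C_n$.
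\end{enumerate}
We claim that the contrast laws are not estimable over $\{F_0,F_1\}$. Consistency along every sequence $\beta_n$ is the same as consistency uniformly in $\beta$. By (ii), it would give tests between $F_0$ and $F_1$ whose error probabilities tend to zero under any prior on $\beta$. Take the prior $X\beta\sim N(0,n^2H)$, independent of $\eps$. Given $\eps$, the law of $HY$ is $N(H\eps,n^2H)$, which is within $\|H\eps\|/n$ of $N(0,n^2H)$ in total variation. So the law of $(MY,HY)$ is within $Cn^{-1/2}$ of the product of the law of $M\eps$ and $N(0,n^2H)$. By (i), the two error probabilities of any test sum to at least $c_0-o(1)$. This proves the claim.

(a) Suppose that $D\le D_0$ along a subsequence, where $D_0\ge0$. If $D\ge0$, take the one-way layout with $p-1$ groups of size two and one group of size $D+2$. If $D<0$, take $n-p$ groups of size two and $2p-n$ groups of size one. Let $F_0$ and $F_1$ be the laws of $\xi-1$ and $1-\xi$, where $\xi$ is standard exponential. Both are in $\cF_*$.

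Residuals of different groups are independent. In groups of size one or two they have the same law under $F_0$ and $F_1$. Both densities are at least $e^{-2}$ on $[-1,1]$, so for the one remaining group the total variation distance is at most $1-(2e^{-2})^{D_0+2}$. This gives (i). For large $n$ there is a group of size two. Its standardized mean is a contrast distributed as $(\eps_1+\eps_2)/\sqrt2$, whose skewness has opposite signs under the two laws. This gives (ii).

(b) Suppose that $n\le mp$ along a subsequence, for some integer $m$. Take a one-way layout with $p$ nonempty groups of size at most $m$. Let $f$ be the density proportional to $(\sin(x/4)/x)^4$. It is even, has a finite variance, and its characteristic function $\phi$ vanishes outside $[-1,1]$. With $\Omega=m+2$ and $u\in\{0,1\}$, let $F_u$ have the density $f(x)(1+\cos(\Omega x-u))$. Its Fourier transform is
\[
\varphi_{F_u}(t)=\sum_{\nu\in\{-1,0,1\}}2^{-|\nu|}e^{\ii u\nu}\phi(t-\nu\Omega).
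\]
This equals $\phi$ near zero, so $F_u$ is a probability law in $\cF$.

The joint characteristic function of the residuals in a group of size $k\le m$ has the form $\prod_{l=1}^k\varphi_{F_u}(t_l)$ with $\sum_lt_l=0$. Expand the product. The term indexed by $(\nu_1,\dots,\nu_k)$ vanishes unless $|t_l-\nu_l\Omega|\le1$ for all $l$. This implies $\Omega|\sum_l\nu_l|\le m$, hence $\sum_l\nu_l=0$, and then the term does not depend on $u$. So $M\eps$ has the same law under $F_0$ and $F_1$, which gives (i). On the other hand, the sum of the errors in the group has characteristic function $2^{-k}e^{\ii uk}$ at $\Omega$, and $e^{\ii k}\ne1$. Thus the two laws of the standardized group mean differ for each of the finitely many $k\le m$. This gives (ii). \qed

\appendix
\section{Additional proofs}

\noindent\textbf{Proof of Corollary~\ref{c:contrasts}.} The first statement follows from \eqref{e:mallows}. Let $F$ have no atoms, let $d_2(G_n,F)\to0$, and let $c_n$ be unit vectors. Order their entries by decreasing modulus. Every subsequence has a further subsequence to which Lemma~\ref{l:prod} applies, and by \eqref{e:mallows} the laws $F[c_n]$ and $G_n[c_n]$ then have a common limit. Since $v+\sum_l(b_l^\infty)^2=1$, this limit has a nondegenerate normal law or a rescaled copy of $F$ as a convolution factor. Its distribution function is therefore continuous, and both sequences of distribution functions converge uniformly. Hence the Kolmogorov distance between $G_n[c]$ and $F[c]$ tends to zero uniformly in $c$. Passing to almost surely convergent subsequences transfers this to $\hat F_n$.

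Both $v'(\hat\beta-\beta)$ and $Y_0-x_0'\hat\beta$ are known multiples of a variable $V$ with law $F[c]$, $\|c\|=1$. Let $F_V$ be its continuous distribution function, and let $\hat\xi$ be the $\pi$-quantile of $\hat F_n[c]$, $\pi\in(0,1)$. On the event that all the Kolmogorov distances are at most $\delta$, we have $|F_V(\hat\xi)-\pi|\le\delta$. As $F_V(V)$ is uniform on $[0,1]$, both $P(V\le\hat\xi)$ and $P(V<\hat\xi)$ are within $\delta+o(1)$ of $\pi$, uniformly in $c$. \qed

\medskip
\noindent\textbf{Proof of Proposition~\ref{p:random}.} The hat matrices of $X$ and $Z$ coincide. Let $\Gamma=\sum_{l\ge2}Z_lZ_l'$, and let $\mathcal B$ be the event $\lambda_{\min}(\Gamma)\ge c_0n$. On $\mathcal B$, the Sherman--Morrison formula gives, for $l\ge2$,
\[
|H_{1l}|=\frac{|Z_1'\Gamma^{-1}Z_l|}{1+Z_1'\Gamma^{-1}Z_1}\le|Z_1'\Gamma^{-1}Z_l|,\qquad\|\Gamma^{-1}Z_l\|^2\le\frac{Z_l'\Gamma^{-1}Z_l}{c_0n}\le\frac1{c_0n}.
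\]
Conditioning on $Z_2,\dots,Z_n$, we get $E[\max_{l\ge2}|H_{1l}|^3\mathbf 1_{\mathcal B}]\le Cn(c_0n)^{-3/2}\to0$. Since $|H_{1l}|\le1$ and the rows are exchangeable, $E\chi_n=E\max_{l\ge2}|H_{1l}|\to0$. Every subsequence thus has a further subsequence along which, almost surely, $X$ eventually has full rank and Assumption~\ref{a:X} holds. We apply Theorem~\ref{t:main2} conditionally on the designs and use bounded convergence. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{c:M}.} By equivariance we may take $\beta=0$. Let $b$ and $\tilde b$ be the M-estimates for error vectors $\xi$ and $\tilde\xi$, and put $u=X(b-\tilde b)$. The estimating equations and the mean value theorem give $X'W(\xi-\tilde\xi-u)=0$, where $W$ is diagonal with entries in $[\rho_-,\rho_+]$. Hence $u'Wu=u'W(\xi-\tilde\xi)$. The Cauchy--Schwarz inequality for the inner product defined by $W$ gives $\|u\|^2\le(\rho_+/\rho_-)\|\xi-\tilde\xi\|^2$. Also
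\[
\int\frac{(v'(b-\tilde b))^2}{v'(X'X)^{-1}v}\,\nu(dv)\le\lambda_{\max}(X'X)\frac{\|b-\tilde b\|^2}p\le\frac{\lambda_{\max}(X'X)}{\lambda_{\min}(X'X)}\,\frac{\|u\|^2}p .
\]
For fixed $G\in\cF$, let the $(\xi_i,\tilde\xi_i)$ be independent optimal couplings of $F$ and $G$, so that $E\|\xi-\tilde\xi\|^2=nd_2^2(F,G)$. Take expectations and then set $G=\hat F_n$. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{c:fun}.} For a law $G$ on the Hilbert space, let $G^v$ be its projection in direction $v$, and let $\sigma_G^2=\int\|x\|^2\,G(dx)$. Let $(v_j)$ be dense in the unit sphere. Applying Algorithm 2 to the responses $\langle Y_i,v_j\rangle$ gives estimators $\hat F_{n,j}$ with $d_2(\hat F_{n,j},F^{v_j})\convP0$. Also $\hat\sigma^2=\sum_i\|\hat\eps_i\|^2/(n-p)\convP\sigma_F^2$. Indeed, Lemma~\ref{l:lln} applies to the first $L$ coordinates in an orthonormal basis, and the contribution of the others has a mean which does not depend on $n$ and vanishes as $L\to\infty$.

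Enumerate a countable $d_2$-dense set of centered laws. Let $\hat F_n$ be the first of them which comes within $1/n$ of the infimum of
\[
|\sigma_G^2-\hat\sigma^2|+\sum_j2^{-j}\min\{1,d_2(G^{v_j},\hat F_{n,j})\}.
\]
This criterion is $d_2$-continuous and is $o_P(1)$ at $G=F$. So every subsequence has a further subsequence along which, almost surely, $\sigma_{\hat F_n}^2\to\sigma_F^2$ and $d_2(\hat F_n^{v_j},F^{v_j})\to0$ for all $j$. Since the second moments are bounded, the latter extends to all directions.

Subtracting the second moments of the first $L$ coordinates from the total, we see that the second moment of the remaining coordinates under $\hat F_n$ converges to its value under $F$. That value is small for large $L$, so $(\hat F_n)$ is tight. The projections identify the weak limit as $F$, and the convergence of second moments gives convergence in $d_2$. Finally, \eqref{e:mallows} holds in a Hilbert space by the same coupling. \qed

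\end{document}
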